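\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\gldim}{gl.dim}
\newcommand{\mC}{\mathcal C}
\newcommand{\mE}{\mathcal E}
\newcommand{\mS}{\mathcal S}
\newcommand{\mV}{\mathcal V}
\newcommand{\ov}{\overline}

\begin{document}

\title{Decidability of modules over tame algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the theory of all modules over a tame algebra, over an infinite computable field, is decidable. This is the tame half of a conjecture of Prest. On the way we show that every finite-dimensional module over a tame algebra is a direct summand of a generator-cogenerator whose endomorphism ring has global dimension at most three.
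\end{abstract}

\tableofcontents

\section{Introduction}

The theory of modules over a ring is decidable if some algorithm tells which first-order sentences hold in every module. Ziegler \cite[\S 9]{Zie} connected this question with the topology of the spectrum which now bears his name. For an algebra over an infinite field, one needs a procedure for deciding inclusions
\[
(\varphi_0/\psi_0)\subseteq(\varphi_1/\psi_1)\cup\dots\cup(\varphi_n/\psi_n)
\]
between basic open sets.

Baur showed that the theory of a vector space with four subspaces is decidable \cite{Ba80}, while with five subspaces it is not \cite{Ba75}. Prest conjectured, see \cite[Chpt.~17]{PreBk} and the introduction to \cite{Gre}, that this is the general pattern: a finite-dimensional algebra over an effectively given field should have a decidable theory of modules exactly when it is tame. On the wild side, Gregory and Prest \cite{GP} proved undecidability for finitely controlled wild algebras. On the tame side, the hereditary case is classical, see \cite[Chpt.~17]{PreBk}, and Gregory \cite{Gre} obtained the first non-domestic examples, the tubular algebras. These positive results rest on detailed knowledge of the modules.

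Here we prove decidability for every tame algebra (Corollary \ref{decidable}). No classification of modules is used. We do not treat the converse implication, nor the counting of finite invariants which arises over finite fields.

Our method has some resemblance to the description, by Laking, Prest and Puninski \cite{LPP}, of the Ziegler spectrum of a domestic string algebra. There a basic neighbourhood looks at a module through a finite window, a finite string, and records of the rest only the direction in which it leaves that window. The indefinite repetition of a band, which no finite window resolves, is handled by passing to a hereditary algebra of type $\widetilde A$. We work with an arbitrary tame algebra. The analogue of the window is a fixed finite-dimensional module $X$. We run a matrix reduction on all modules at once, but pass over the blocks of the matrix which do not meet $X$. When a repetition appears we deal with it in one step, using a quiver of type $\widetilde A_2$.

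The outcome is that $X$ is a direct summand of a generator-cogenerator $G$ with $\gldim\End(G)\le3$ (Theorem \ref{cofinal}). The case $X=0$ says that tame algebras have representation dimension at most three, which is a recent theorem of Chen, Chen, Wen and Xia \cite{CCWX}. We do not use their result, and it is the freedom to prescribe $X$ that we need. It turns an inclusion of basic open sets into a question about the vanishing of $\Hom$ and $\Ext$ over a hereditary algebra. That question can be answered even though the hereditary algebra is usually wild.

The reduction steps are modelled on those of Drozd \cite{Dro} and Crawley-Boevey \cite{CB}, and on Belitski\u\i's algorithm as presented by Sergeichuk \cite{Ser}. The use of classes closed under submodules to bound global dimension goes back to Auslander \cite{Aus}. The construction in Section \ref{secher} is a variant of one used for universal localisations and perpendicular categories \cite{Sch,GL}.

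\vspace{4pt}

Until Section \ref{secrecipe}, $K$ is an algebraically closed field, $A$ is a finite-dimensional $K$-algebra and $D=\Hom_K(-,K)$. Modules are finite-dimensional unless we call them arbitrary. Functors are $K$-linear and, until Section \ref{seccomp}, take finite-dimensional values. We refer to \cite{ARS} for representation theory, to \cite{DRSS} for relative exact structures and to \cite{PreNBK} for pp formulas and the Ziegler spectrum.

We first introduce the algebras and the category of projective presentations. Then we describe the enlarged sets of morphisms which record the progress of the reduction. Tameness enters in Section \ref{secbdd}, and the reduction is carried out in Section \ref{secremove}. Section \ref{seccomp} contains the decision procedure.

\section{The algebras}

The algebra $A$ is {\bf tame} if, for each $n$, there are finitely many $A$-$K[x]$-bimodules, free of finite rank over $K[x]$, whose fibres at the points of $K$ include every indecomposable module of dimension $n$. Algebras of finite type count as tame. If $A$ is tame then so is $A^{\rm op}$. We need just one consequence of the definition.

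\begin{lemma}\label{param}
Let $A$ be tame and let $L_1,L_0$ be projective modules. If the members of an affine subspace of $\Hom_A(L_1,L_0)$ have pairwise non-isomorphic cokernels, then that subspace has dimension at most $\dim L_0$.
\end{lemma}
\begin{proof}
Taking direct sums, we cover the modules of dimension at most $\dim L_0$ by finitely many algebraic families $(M_z)$, each with at most $\dim L_0$ parameters. By Chevalley's theorem the pairs $(p,z)$, with $p$ in our subspace and $\coker p\cong M_z$, form a constructible set. It projects onto the subspace, and projects injectively to the disjoint union of the parameter spaces.
\end{proof}

Call a module $G$ a {\bf short generator} if $A\in\add G$ and every module $N$ fits into an exact sequence
\begin{equation}\label{short}
0\to G_1\to G_0\to N\to0,\qquad G_0,G_1\in\add G,
\end{equation}
which stays exact under $\Hom(G,-)$. The next lemma is essentially in \cite{Aus}.

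\begin{lemma}\label{aus}
A generator-cogenerator $G$ is short if and only if $\Gamma=\End(G)$ has global dimension at most $3$. In that case an arbitrary module $N$ has a $\Hom(G,-)$-exact resolution as in \eqref{short}, with $G_0,G_1$ possibly infinite direct sums of copies of $G$.
\end{lemma}
\begin{proof}
A $\Gamma$-module has a projective presentation induced by a map in $\add G$. Its second syzygy is then $\Hom(G,N)$, where $N$ is the kernel of that map. So $\gldim\Gamma\le3$ if $G$ is short.

Conversely, an arbitrary module $N$ is the kernel of a map between injectives. Hence $\Hom(G,N)$ is a second syzygy and has projective dimension at most $1$. This gives a resolution whose terms are summands of direct sums of copies of $G$, finite sums if $N$ is finite-dimensional. For the last statement, add the identity map of a large enough direct sum of copies of $G$.
\end{proof}

\begin{lemma}\label{euclid}
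Let $\Lambda$ be the path algebra of a quiver without oriented cycles whose components are Dynkin or Euclidean. Every $\Lambda$-module is a summand of a short generator.
\end{lemma}
\begin{proof}
We may assume that the quiver is connected. In the Dynkin case use all the indecomposables. In the Euclidean case take $G=P\oplus R\oplus I$, with the three parts chosen as follows and large enough to contain the given module.

Let $I$ be the sum of a finite set of indecomposable preinjectives closed under successors. Let $R$ be the sum of all indecomposables up to some regular length in finitely many tubes. Since $\dim\Hom(\tau^{-n}\Lambda,R)=\dim R$, the indecomposable preprojectives cogenerated by $R$ have bounded length, so are finite in number. Let $P$ be the sum of a finite set of indecomposable preprojectives which contains these and the projectives and is closed under predecessors.

An indecomposable submodule of $(P\oplus R)^m$ either has a nonzero map to $P$ or is cogenerated by $R$. In both cases it lies in $\add(P\oplus R)$. If $N\notin\add I$ is indecomposable then $\Hom(I,N)=0$. So a right $\add(P\oplus R)$-approximation of $N$ gives \eqref{short}.
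\end{proof}

\section{The presentations}

\subsection{Coherent functors}

Let $\mC$ be the category whose objects $M$ are maps $p_M:M_1\to M_0$ between projective $A$-modules, with commutative squares as morphisms. Put
\begin{gather*}
H^0(M,N)=\Hom_A(M_1,N_1)\times\Hom_A(M_0,N_0),\qquad B^0(M,N)=\Hom_A(M_1,N_0),\\
d:H^0(M,N)\to B^0(M,N),\qquad df=f_0p_M-p_Nf_1 .
\end{gather*}
Then $H^0$ is a category with the same objects as $\mC$, and $B^0$ is a bimodule over it. We have $d(gf)=g\,df+(dg)f$, and $\ker d=\Hom_\mC$. For $\beta\in B^0(N,N)$ we write $N+\beta$ for the object with map $p_N+\beta$.

By a {\bf sequence} we mean a termwise split short exact sequence $0\to N\to L\to M\to0$ in $\mC$. Each $\beta\in B^0(M,N)$ gives one, with $L=(N\oplus M)+\beta$. In this way $\coker d$ is identified with the group of such extensions of $M$ by $N$.

A functor from $\mC$ to vector spaces is {\bf coherent} if it is finitely presented. Coherent functors are closed under cokernels and extensions. They are also closed under kernels, because $\mC$ has weak cokernels. Indeed, given a morphism with termwise cokernel $U_1\to U_0$, take a left approximation $U_1\to Q_1$ by a projective, and then such an approximation $Q_0$ of the pushout. The resulting object $Q_1\to Q_0$ is a weak cokernel.

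The functors $N\mapsto N_0$, $N\mapsto N_1$ and $N\mapsto\ker p_N$ are represented by $(0\to A)$, $(A\xrightarrow{1}A)$ and $(A\to0)$. Every functor on $H^0$ has the form $N\mapsto (U_1\otimes_AN_1)\oplus(U_0\otimes_AN_0)$, so its restriction to $\mC$ is coherent. Hence so is $D\Hom_\mC(-,Z)$, which is the cokernel of $DB^0(-,Z)\to DH^0(-,Z)$.

\subsection{Exact structures}

Let $\mE$ be a class of sequences, and let $\theta$ be a morphism between coherent functors which are exact on $\mE$. A sequence in $\mE$ has a connecting map $(\ker\theta)(M)\to(\coker\theta)(N)$. Denote by $\mE_\theta$ the class of those for which this map is zero. These are the members of $\mE$ on which $\ker\theta$, equivalently $\coker\theta$, is exact. A {\bf structure} is a class obtained from the class of all sequences by finitely many steps $\mE\mapsto\mE_\theta$.

\begin{lemma}\label{proj}
Every structure is the class of $\Hom_\mC(P,-)$-exact sequences for some object $P$ having $(0\to A)$ and $(A\xrightarrow{1}A)$ as summands.
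\end{lemma}
\begin{proof}
Suppose that $P$ works for $\mE$, and put $F=\ker\theta$. Choose a projective cover $\Hom_\mC(Z,-)\to F$, given by $z\in F(Z)$. We claim that $P\oplus Z$ works for $\mE_\theta$. Clearly a $\Hom_\mC(Z,-)$-exact member of $\mE$ lies in $\mE_\theta$.

Connecting maps are natural, so $\mE_\theta$ is closed under pullbacks. It remains to show that a member of $\mE_\theta$ ending in $q:L\to Z$ splits. Lift $z$ to $F(L)$ and write the lift as $F(s)z$ with $s:Z\to L$. Then $qs$ fixes $z$, so is invertible by minimality of the cover.
\end{proof}

Thus a structure $\mE$ makes $\mC$ an exact category with enough projectives, namely $\add P$. We write $\Ext_\mE$ for its first extension group and call $\mE$ {\bf hereditary} if $\Ext^2_\mE=0$. As usual, it is equivalent that each $\Ext_\mE(M,-)$ be right exact on $\mE$, or that each $M$ have a resolution $0\to P''\to P'\to M\to0$ in $\mE$ with $P',P''\in\add P$. The class of all sequences is hereditary, since $B^0(M,-)$ is exact.

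We will use the following consequence of the snake lemma.

\begin{lemma}\label{crit}
Let $\mE'\subseteq\mE$ be structures, with $\mE$ hereditary. If each functor $\Ext_\mE(M,-)/\Ext_{\mE'}(M,-)$ is exact on $\mE'$, then $\mE'$ is hereditary.\qed
\end{lemma}

\begin{lemma}\label{pull}
Let $\mE$ be hereditary and let $\Lambda$ be as in \ref{euclid}. Suppose that $\Psi:\mC\to\Lambda\text{-}{\rm mod}$ is coherent, is exact on $\mE$ and induces surjections
\[
\Ext_\mE(M,N)\to\Ext^1_\Lambda(\Psi M,\Psi N).
\]
Given finitely many finitely presented functors $\Phi$ on $\Lambda\text{-}{\rm mod}$, there is a hereditary structure $\mE'\subseteq\mE$ on which each $\Phi\Psi$ is exact, and which contains every member of $\mE$ split by $\Psi$.
\end{lemma}
\begin{proof}
Each $\Phi$ has a resolution of length at most two by representable functors. By \ref{euclid} there is a short generator $G$ such that the representing modules lie in $\add G$. Then each $\Phi$ is exact on $\Hom(G,-)$-exact sequences.

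Let $\mE'$ consist of the members of $\mE$ on which $\Hom(G,\Psi-)$ is exact. It is a structure, since this functor is the kernel of a map between sums of copies of $\Psi$. By the surjectivity assumption, $\Ext_\mE/\Ext_{\mE'}$ is obtained by composing $\Ext^1_\Lambda/\Ext^1_G$ with $\Psi$, where $\Ext_G$ refers to the $\Hom(G,-)$-exact sequences. For such a sequence, the long exact sequences for $\Ext_\Lambda$ and $\Ext_G$ have the same $\Hom$ terms, and both stop after degree one. So the quotient is exact, and \ref{crit} applies.
\end{proof}

\subsection{Duality}\label{secdual}

The functor $(-)^*=\Hom_A(-,A)$ is a duality between $\mC$ and the corresponding category for $A^{\rm op}$. The dual of a functor $F$ is $DF((-)^*)$. This operation preserves coherence, since each $D\Hom_\mC(-,Z)$ is coherent, and it interchanges kernels and cokernels. So it preserves structures and hereditary structures. The definitions in the next section are also self-dual.

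\section{The morphisms}

\subsection{Levels}

We pass from $H^0$ to $\Hom_\mC$ by imposing the equation $df=0$ a little at a time. A {\bf level} is a family of subspaces $B(M,N)\subseteq B^0(M,N)$ such that, with $H=d^{-1}B$:

\noindent $\bullet$ $B$ is closed under composition with $H$ on both sides, so that $H$ is a category containing $\mC$;

\noindent $\bullet$ for $\beta\in B(N,N)$, the pair $u$ of identity maps is an isomorphism $N\to N+\beta$ in $H$.

Since $du=-u\beta$ and $d(u^{-1})=\beta u^{-1}$, any $H$-sub-bimodule $B'$ of $B$ is again a level. Its category $H'$ is the kernel of the derivation
\[
\delta:H\to B/B'
\]
induced by $d$. We keep this notation throughout. Note that a sequence given by an element of $B$ splits in $H$.

Idempotents split in $H$. For if $e\in H(N,N)$ is idempotent, then $e_0p_N(1-e_1)=(de)(1-e)$ and $(1-e_0)p_Ne_1=-(1-e)de$ lie in $B$. After these are subtracted from $p_N$, the map $e$ is an idempotent in $\mC$.

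So $H$ is a Krull--Schmidt category, and $\rad$ will denote its radical. An $H$-indecomposable object $Y$ gives the simple functor $S_Y=H(Y,-)/\rad(Y,-)$. Equivalently, $S_Y(N)$ is the quotient of $H(Y,N)$ by the kernel of the composition pairing
\begin{equation}\label{pair}
H(Y,N)\times H(N,Y)\to H(Y,Y)/\rad(Y,Y)=K .
\end{equation}

For functors $V,W$ on $H$, the {\bf block} $[V,W]$ is the $H$-bimodule
\[
(M,N)\mapsto\Hom_K(V(M),W(N)).
\]
A subfunctor $V_1\subseteq V$ gives a quotient $[V_1,W]$ with kernel $[V/V_1,W]$. A subfunctor $W_1\subseteq W$ gives a quotient $[V,W/W_1]$ with kernel $[V,W_1]$.

\subsection{Stages}

Fix an object $X$ of $\mC$. Let $B$ be a level and $\mE$ a structure. A {\bf piece} is an indecomposable summand of $X$ in $H$; we identify isomorphic pieces. A functor on $H$ is

\noindent $\bullet$ {\bf good} if its restriction to $\mC$ is coherent and exact on $\mE$;

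\noindent $\bullet$ {\bf passive} if it is good and vanishes on $X$;

\noindent $\bullet$ {\bf adapted} if it has a finite filtration with good factors, each of which is passive or of the form $S_Y$ with $Y$ a piece.

\noindent If two terms of a short exact sequence of functors are good then so is the third.

We say that $(B,\mE)$ is a {\bf stage} if:
\begin{itemize}
\item[(S1)] $\mE$ is hereditary and contains the sequences given by elements of $B$;
\item[(S2)] $H(Y,-)$, $DH(-,Y)$ and $S_Y$ are good for every piece $Y$;
\item[(S3)] the $H$-bimodule $B$ has a finite filtration by blocks $[V,W]$ with $V,W$ adapted.
\end{itemize}
A stage remains a stage if we shrink $\mE$ while keeping (S1).

The level $B^0$, with the class of all sequences, is a stage. Indeed, every functor on $H^0$ is good and of finite length, hence adapted. Also $B^0(M,N)=M_1^*\otimes_AA\otimes_AN_0$, so a composition series of the bimodule $A$ gives (S3). Our aim is to reach a stage with $B=0$.

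Let $(B,\mE)$ be a stage. In what follows $B'\subseteq B$ is always an $H$-sub-bimodule such that both $B'$ and $B/B'$ have filtrations as in (S3). We say that $B/B'$ {\bf can be removed} if there is $\mE'\subseteq\mE$ such that $(B',\mE')$ is a stage and all adapted functors remain adapted. To verify this it is enough to check (S1), (S2) and that the old functors $S_Y$ remain adapted.

\begin{lemma}\label{easy}
In each of the following cases $B/B'$ can be removed, with no change in the structure, the pieces or their simple functors.

\noindent (1) $B/B'=[V,W]$ with $V$ and $W$ passive.

\noindent (2) $\delta$ maps $\rad(M,N)$ onto $(B/B')(M,N)$ for all $M,N$.
\end{lemma}
\begin{proof}
In case (1), $H'(Y,-)=H(Y,-)$ and $H'(-,Y)=H(-,Y)$ for every $H$-summand $Y$ of $X$.

In case (2), $H=H'+\rad$, so $H'$ and $H$ agree modulo their radicals. The functor $H'(Y,-)$ is the kernel of the surjection $H(Y,-)\to(B/B')(Y,-)$ between good functors, so it is good. The same follows for $DH'(-,Y)$ by duality.
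\end{proof}

When $B/B'=[V,W]$, we say that $\delta$ is {\bf inner} if there are linear maps $c_N:V(N)\to W(N)$ such that
\begin{equation}\label{innereq}
\delta(h)=W(h)c_M-c_NV(h)\qquad\text{for all }h\in H(M,N).
\end{equation}

\begin{lemma}\label{inner}
Let $B/B'=[V,W]$, where $V$ is generated by $y\in V(Y)$. Suppose that $\delta(f)y=0$ for every $f\in H(Y,N)$ with $V(f)y=0$. Then $\delta$ is inner.
\end{lemma}
\begin{proof}
Define $c_N(V(f)y)=-\delta(f)y$. The identity
\[
\delta(h)V(f)y=\delta(hf)y-W(h)\delta(f)y
\]
then gives \eqref{innereq}.
\end{proof}

\section{Bounded functors}\label{secbdd}

In this section $(B,\mE)$ is a stage. Suppose that $B$ has a quotient $[S_Y,W]$, with $Y$ a piece and $W$ passive. Identify $S_Y(Y)$ with $K$. If $f\in\rad(Y,N)$ then $S_Y(f)=0$, so $\delta(hf)=W(h)\delta(f)$. Hence $\delta$ restricts to a morphism of good functors $\rad(Y,-)\to W$.

The next lemma is the only place where tameness is used.

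\begin{lemma}\label{four}
Let $A$ be tame and let $T$ be the cokernel of $\rad(Y,-)\to W$. Then $\dim T(N)\le4$ for every $H$-indecomposable $N$.
\end{lemma}
\begin{proof}
Suppose that $\dim T(N)\ge5$. Since $T(Y)=0$, we have $N\not\cong Y$ and so $S_Y(N)=0$. The local algebra $H(N,N)$ preserves a complete flag in $T(N)$, and acts on all its factors through the same homomorphism to $K$. Let $t_1,t_2,\dots$ be a basis adapted to this flag.

Fix $n$ and a diagonal $n\times n$ matrix $a$ with distinct entries. For each $n\times n$ matrix $b$ with first row $(1,\dots,1)$, consider the following subspaces $U_1,\dots,U_5$ of $K^{2n}$: the two coordinate copies of $K^n$ and the graphs of $1$, $a$ and $b$. These quintuples are pairwise non-isomorphic. For an isomorphism conjugates $b$ by a matrix commuting with $a$, and the condition on first rows makes that diagonal matrix scalar.

Put $L=N^{2n}\oplus Y^{5n}$, so $S_Y(L)=K^{5n}$ and $T(L)=T(N)\otimes K^{2n}$. Choose $\beta_b\in B(Y^{5n},N^{2n})$, depending affinely on $b$, such that the induced map $\ov\beta_b:S_Y(L)\to T(L)$ has image $\bigoplus_{i=1}^5t_i\otimes U_i$.

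An isomorphism $L+\beta_b\to L+\beta_{b'}$ in $\mC$ is an $H$-automorphism $g$ of $L$ with $dg=\beta_{b'}g-g\beta_b$. Project this equation to $[S_Y,T]$. The left side depends only on the component $Y^{5n}\to N^{2n}$ of $g$. That component is radical, so the left side vanishes by definition of $T$. Thus $T(g)$ carries $\im\ov\beta_b$ onto $\im\ov\beta_{b'}$. But $T(g)$ preserves our flag tensored with $K^{2n}$ and acts on all its factors by the same matrix. So the two quintuples are isomorphic, and $b=b'$.

An object of $\mC$ is determined up to isomorphism by its two terms and its cokernel. Therefore the maps $p_L+\beta_b$ have pairwise non-isomorphic cokernels. By \ref{param}, $n^2-n\le\dim L_0$. Since $\dim L_0$ is linear in $n$, this fails for large $n$.
\end{proof}

\begin{prop}\label{bounded}
Let $T$ be the cokernel, or the kernel, of a morphism between good functors on $H$. Suppose that $\dim T(N)$ is bounded on $H$-indecomposables. Then there is a stage $(B,\mE')$, with $\mE'\subseteq\mE$, at which $T$ is good.
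\end{prop}
\begin{proof}
By duality we may suppose that $T$ is a cokernel, so is right exact on $\mE$. Let $P$ be as in \ref{proj}. Put $\Gamma=H(P,P)$ and $\Psi=H(P,-)$, a functor from $H$ to right $\Gamma$-modules.

By (S1) each element of $B(P,N)$ gives a split sequence, so lies in the image of $d$. We obtain an exact sequence
\[
0\to\Hom_\mC(P,N)\to H(P,N)\to B(P,N)\to0,
\]
and similarly for each object of $\add P$. By (S3), $B(P,-)$ is good and $B(-,N)$ is exact on $\mE$. In particular $\Psi$ is good.

Take a resolution $0\to P''\to P'\to M\to0$ in $\mE$ by objects of $\add P$. Its image under $\Psi$ shows that $\Psi M$ has projective dimension at most $1$. Since $B(P',N)\to B(P'',N)$ is onto, $H(P'',N)$ is the sum of $\Hom_\mC(P'',N)$ and the image of $H(P',N)$. This says that
\begin{equation}\label{onto}
\Ext_\mE(M,N)\to\Ext^1_\Gamma(\Psi M,\Psi N)\quad\text{is surjective.}
\end{equation}
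Put $J=DT(P)$. The natural map $DT(M)\to\Hom_\Gamma(\Psi M,J)$ is an isomorphism on $\add P$. By the same resolution it is an isomorphism for all $M$.

Let $\ov\Psi N$ be the image of $\Psi N\to\Hom_K(T(P),T(N))$. This is the largest quotient of $\Psi N$ cogenerated by $J$, and $\ov\Psi$ is a functor on $H$ which is coherent on $\mC$. Let $\mS$ be the category of summands of the modules $\ov\Psi N$. By hypothesis its indecomposables have bounded length. We claim that they are finite in number.

For any $\Gamma$-module $U$ the functor $\Hom_\Gamma(U,\ov\Psi-)$ is coherent, hence finitely generated. So $U$ has a left $\mS$-approximation. Following a left almost split map of $\Gamma$-modules by such an approximation, we see that each indecomposable of $\mS$ has a left almost split map in $\mS$. Now every indecomposable of $\mS$ receives a nonzero map from the left $\mS$-approximation of $\Gamma$. Factor this map repeatedly through left almost split maps. By the Harada--Sai lemma, the given indecomposable appears as a summand after a bounded number of steps. This proves the claim (the argument is the usual one, cf.~\cite{AS}).

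Write $\mS=\add J'$ and let $\mE'$ consist of the members of $\mE$ on which $\Hom_\Gamma(\Psi-,J')$ is exact. This is a structure, since the $K$-dual of that functor is the cokernel of a map between sums of copies of $\Psi$. It contains the sequences given by elements of $B$, as these split in $H$.

Every map $\Psi N\to J'$ factors through $\ov\Psi N$, which lies in $\add J'$. This has two consequences. First, $\Ext_{\mE'}(M,N)$ is the kernel of the map
\[
\Ext_\mE(M,N)\to\Ext^1_\Gamma(\Psi M,\ov\Psi N),
\]
which is surjective by \eqref{onto} and the bound on projective dimension. Second, $\ov\Psi$ takes members of $\mE'$ to split exact sequences. So $\mE'$ is hereditary by \ref{crit}, and $DT=\Hom_\Gamma(\ov\Psi-,J)$ is exact on $\mE'$.
\end{proof}

\section{Removing blocks}\label{secremove}

In this section $A$ is tame and $(B,\mE)$ is a stage.

\subsection{Blocks which are arrows of a quiver}

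\begin{lemma}\label{quiver}
Let $\Delta$ be a quiver as in \ref{euclid}, and let $\Delta^-$ be obtained from it by deleting some arrows. Let $\Psi^-$ be a functor from $H$ to representations of $\Delta^-$ whose vertex functors $F_i$ are good. Suppose that:

\noindent (a) $B/B'$ is the direct sum of the blocks $[F_i,F_j]$ over the deleted arrows $i\to j$, and each component of $\delta$ is inner;

\noindent (b) $\Ext^1_{\Delta^-}(\Psi^-M,\Psi^-N)=0$ for all $M,N$;

\noindent (c) $\Psi^-$ is surjective on morphisms from $X$ and on morphisms to $X$.

\noindent Extend $\Psi^-N$ to a representation $\Psi N$ of $\Delta$ by using the maps $c_N$ of \eqref{innereq}. Then $\Psi$ is a functor on $H'$ which has property (c), and $B/B'$ can be removed. Moreover, given finitely many finitely presented functors $\Phi$ on representations of $\Delta$, we can arrange that each $\Phi\Psi$ is adapted at the new stage.
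\end{lemma}
\begin{proof}
By \eqref{innereq}, $H'$ consists of those $h\in H$ for which $\Psi^-h$ is a morphism of representations of $\Delta$. This gives the first assertion.

Let $\beta\in B(M,N)$ and $L=(N\oplus M)+\beta$. Apply \eqref{innereq} to the $H$-isomorphism $u:N\oplus M\to L$. It shows that $\Psi L$ is obtained from $\Psi N\oplus\Psi M$ by adding the components of $\beta$ to the maps on the deleted arrows. By (b), every extension of $\Psi M$ by $\Psi N$ has this form. So, by (S1), Lemma \ref{pull} applies to $\Psi$. Any structure $\mE'$ which it provides satisfies (S1) for $B'$. It remains to see that only finitely many functors need to be made exact.

By (b), the functor $\Hom_{\Delta^-}(\Psi^-X,\Psi^--)$ is good. By (c), so is the kernel $F$ of the map to it from $H(X,-)$. There is an exact sequence
\[
0\to F\to H'(X,-)\to\Hom_\Delta(\Psi X,\Psi-)\to0 .
\]
So we can make $H'(X,-)$ good, and similarly $DH'(-,X)$. Their direct summands are then good too.

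Let $Y$ be a piece for $H'$, with simple functor $S'_Y$. If $\Psi Y=0$ then the morphisms to and from $Y$ are unchanged, so $Y$ is a piece for $H$ and $S'_Y=S_Y$. Otherwise (c) shows that $\Psi Y$ is indecomposable and, by \eqref{pair}, that $S'_Y=S_{\Psi Y}\Psi$. Here $S_{\Psi Y}$ is a simple functor on representations of $\Delta$. It is finitely presented, by the existence of almost split maps. Thus we can arrange (S2). Note that every indecomposable summand of $\Psi X$ is such a $\Psi Y$.

Any finitely presented $\Phi$ has a finite filtration with finitely presented factors, each of which vanishes on $\Psi X$ or is some $S_{\Psi Y}$. To see this, take the subfunctor generated by a nonzero element of some $\Phi(\Psi Y)$, together with its radical, and use induction on $\dim\Phi(\Psi X)$. So we can make $\Phi\Psi$ adapted.

Finally let $Y$ be a piece for $H$. If $\Psi^-Y=0$ then $Y$ is a piece for $H'$ with the same simple functor. Otherwise $S_Y=S_{\Psi^-Y}\Psi^-$, as above. This has the form $\Phi\Psi$ with $\Phi$ finitely presented, so can be made adapted.
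\end{proof}

\subsection{Blocks with one passive side}

\begin{lemma}\label{side}
Suppose that $B/B'=[S_Y,W]\oplus[V,S_Z]$, where $Y,Z$ are pieces, possibly equal, and $V,W$ are passive. Then $B/B'$ can be removed, and the pieces do not change. We can arrange that, at the new stage, there are an adapted subfunctor $V^\flat\subseteq S_Y$ and an adapted quotient $S_Z\to W^\flat$ such that:

\noindent (1) $S_Y/V^\flat$ and $\ker(S_Z\to W^\flat)$ are passive;

\noindent (2) $V^\flat$ is generated, over $H'$, by $V^\flat(Y)=K$;

\noindent (3) the maps $W^\flat(g):W^\flat(N)\to W^\flat(Z)=K$, for $g\in H'(N,Z)$, have zero common kernel.
\end{lemma}
\begin{proof}
The bimodule $B/B'$ vanishes on pairs of $H$-summands of $X$. So the pieces are the same at all levels between $B$ and $B'$.

Let $R\subseteq W$ be the image of $\rad(Y,-)\to W$ and put $T=W/R$. Dually, let $T'$ be the kernel of $V\to D\rad(-,Z)$. By \ref{four}, its dual and \ref{bounded}, we may shrink $\mE$ so that $T$ and $T'$ are good. Then $T$, $R$, $T'$ and $V/T'$ are all passive. Define $B'\subseteq B^+\subseteq B$, with category $H^+$, by
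\[
B/B^+=[S_Y,T]\oplus[T',S_Z],\qquad B^+/B'=[S_Y,R]\oplus[V/T',S_Z].
\]

By \ref{inner} and its dual, both components of the derivation into $B/B^+$ are inner, say with maps
\[
b_N:S_Y(N)\to T(N),\qquad b'_N:T'(N)\to S_Z(N).
\]
These are the arrows of a quiver $\Delta$, of type $A_2\sqcup A_2$ if $Y\ne Z$ and of type $A_3$ if $Y=Z$. Take $\Delta^-$ to have no arrows. Condition \ref{quiver}(b) is trivial, and (c) holds because $T(X)=T'(X)=0$ and $H/\rad$ is semisimple. So we can remove $B/B^+$, making the kernels, images and cokernels of $b$ and $b'$ adapted.

Put $V^\flat=\ker b$ and $W^\flat=\coker b'$. Then (1) holds. Since $\Psi Y$ and $\Psi Z$ are simple representations, we have
\[
\Hom_\Delta(\Psi Y,\Psi N)=V^\flat(N),\qquad \Hom_\Delta(\Psi N,\Psi Z)=DW^\flat(N).
\]
So (2) and (3) hold over $H^+$, by property (c) for $\Psi$.

Now let $h\in H(M,Y)$ and $r\in\rad(Y,N)$, with the radical taken in $H$. The component of $\delta(rh)$ in $[S_Y,W]$ is $\delta(r)S_Y(h)$, because $W(Y)=0$. Its component in $[V,S_Z]$ is zero, because $V(Y)=0$ and $S_Z(r)=0$. So $rh\in H^+$, and the elements $\delta(rh)$ span $[S_Y,R](M,N)$. With the dual argument, this shows that $\delta$ maps $H^+\cap\rad$ onto $B^+/B'$.

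The ideal $H^+\cap\rad$ lies in the radical of $H^+$, so \ref{easy}(2) removes $B^+/B'$. Moreover $H^+=H'+(H^+\cap\rad)$, and $\rad$ acts as zero on $S_Y$ and $S_Z$. Hence (2) and (3) hold over $H'$.
\end{proof}

\subsection{The general block}

\begin{prop}\label{block}
If $B/B'=[V,W]$ with $V,W$ adapted, then $B/B'$ can be removed.
\end{prop}
\begin{proof}
We use induction on the {\bf weight} $\dim V(X)+\dim W(X)$, for all stages at once. If the filtration of $V$, or of $W$, has two factors which are not passive, then we can divide the block into two blocks of smaller weight and remove these in turn. So assume that each has at most one such factor.

If both functors are passive, use \ref{easy}(1). Suppose that only $W$ is passive, and take $V_1\subseteq V_2\subseteq V$ with $V_2/V_1=S_Y$ and with $V_1$, $V/V_2$ passive. We remove successively $[V_1,W]$ by \ref{easy}(1), then $[S_Y,W]$ by \ref{side} (with second summand zero), and then $[V/V_2,W]$ by \ref{easy}(1). The case where only $V$ is passive is dual.

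In the remaining case take $V_1\subseteq V_2$ as before, and similarly $W_1\subseteq W_2\subseteq W$ with $W_2/W_1=S_Z$. The quotient $[V_2,W/W_1]$ has a kernel filtered by $[V_2,W_1]$ and $[V/V_2,W]$, which have smaller weight. So we may assume that $V_2=V$ and $W_1=0$. Put $\ov W=W/S_Z$. We have levels $B\supseteq B_1\supseteq B_2\supseteq B'$, with categories $H\supseteq H_1\supseteq H_2\supseteq H'$, such that
\[
B/B_1=[V_1,\ov W],\quad B_1/B_2=[S_Y,\ov W]\oplus[V_1,S_Z],\quad B_2/B'=[S_Y,S_Z].
\]
Remove the first factor by \ref{easy}(1) and the second by \ref{side}, obtaining $V^\flat$ and $W^\flat$. For the third, consider the original derivation $\delta:H\to[V,W]$. Since $\delta(1)=0$, one of the following two cases holds.

\vspace{4pt}
\noindent {\em Case 1: $\delta(r)\ne0$ for some radical $r\in H(Y,Z)$.}

On pieces, $V$ agrees with $S_Y$ and $W$ with $S_Z$. So $V(r)=0$ and $W(r)=0$. For $h\in H(M,Y)$ and $g\in H(Z,N)$ we therefore have
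\[
\delta(grh)=W(g)\,\delta(r)\,V(h).
\]
These elements lie in $[S_Y,S_Z](M,N)$ and span it. So the maps $grh$ belong to $H_2$, and hence to its radical. Now \ref{easy}(2) removes $B_2/B'$.

\vspace{4pt}
\noindent {\em Case 2: $\delta$ vanishes on $H(Y,Z)$.}

The block $[S_Y,S_Z]$ has the quotient $[V^\flat,W^\flat]$. By \ref{side}(1), the kernel is filtered by two blocks which each have a passive side, and so have smaller weight. It is therefore enough to remove $[V^\flat,W^\flat]$. Let $\delta^\flat$ be the derivation from $H_2$ to this block.

Let $f\in H_2(Y,N)$ with $V^\flat(f)=0$. For every $g\in H_2(N,Z)$ we have
\[
W^\flat(g)\,\delta^\flat(f)=\delta^\flat(gf)-\delta^\flat(g)V^\flat(f)=0 .
\]
So $\delta^\flat(f)=0$ by \ref{side}(3). By \ref{side}(2) and \ref{inner}, $\delta^\flat$ is inner, with maps $c_N:V^\flat(N)\to W^\flat(N)$.

Let $\Sigma_Y$ and $\Sigma_Z$ be the simple functors on $H_2$ at $Y$ and $Z$. By \ref{side}(2) and (3) there are an epimorphism $V^\flat\to\Sigma_Y$ and a monomorphism $\Sigma_Z\to W^\flat$. These define a functor $\Psi^-$ to representations of a quiver $\Delta^-$ with two arrows, in which the vertices $\Sigma_Y$ and $\Sigma_Z$ coincide if $Y=Z$. Adding the arrow $c$ gives a quiver $\Delta$ without oriented cycles. It has type $A_4$ if $Y\ne Z$ and type $\widetilde A_2$ if $Y=Z$. We check conditions (b) and (c) of \ref{quiver}.

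If $Y\ne Z$ then $\Psi^-N$ is injective on one component of $\Delta^-$ and projective on the other. If $Y=Z$ then $\Psi^-N$ is a sum of representations
\[
K\to0\to0,\qquad K\xrightarrow{1}K\xrightarrow{1}K,\qquad 0\to0\to K,
\]
and there are no extensions among these. So (b) holds in both cases.

The functor $\Psi^-$ vanishes on the pieces other than $Y$ and $Z$. The representation $\Psi^-Y$ is the projective at the vertex $V^\flat$ and also the injective at $\Sigma_Y$ if $Y\ne Z$. In that case $\Psi^-Z$ is the projective at $\Sigma_Z$ and the injective at $W^\flat$. If $Y=Z$ then $\Psi^-Y$ is the projective at $V^\flat$ and the injective at $W^\flat$. So (c) follows from the surjectivity of the four maps
\begin{align*}
H_2(Y,N)&\to V^\flat(N), & H_2(Z,N)&\to\Sigma_Z(N),\\
H_2(N,Y)&\to D\Sigma_Y(N), & H_2(N,Z)&\to DW^\flat(N).
\end{align*}
Thus \ref{quiver} removes $[V^\flat,W^\flat]$.
\end{proof}

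\begin{theorem}\label{cofinal}
Let $A$ be a tame algebra over an algebraically closed field. Every finite-dimensional $A$-module is a direct summand of a finite-dimensional generator-cogenerator $G$ with $\gldim\End(G)\le3$.
\end{theorem}
\begin{proof}
Let $U$ be the given module. Take for $X$ the direct sum of $(A\to0)$ and a projective presentation of $U\oplus A\oplus DA$. Starting from $B^0$ and applying \ref{block} to each of its finitely many blocks, we reach a stage $(0,\mE)$. There $H=\Hom_\mC$, so $X$ is projective for the hereditary structure $\mE$. Let $P$ be as in \ref{proj} and put $G=\coker p_P$. Since $X\in\add P$, we may replace $P$ by a power and assume that $U\oplus A\oplus DA$ is a summand of $G$.

As $(A\to0)$ is projective, the functor $M\mapsto\ker p_M$ is exact on $\mE$. By the snake lemma, so is $M\mapsto\coker p_M$. Given a module $N$, choose a presentation $M$ of it and a resolution $0\to P''\to P'\to M\to0$ in $\mE$ by objects of $\add P$. Taking cokernels gives an exact sequence as in \eqref{short}. Every map $G\to N$ is induced by a map $P\to M$, which lifts to $P'$. So $G$ is short, and \ref{aus} applies.
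\end{proof}

\section{Computing with basic open sets}\label{seccomp}

From now on $K$ is also computable. Thus we can do linear algebra, and find eigenvalues, effectively. Algebras and finite-dimensional modules are given by structure constants.

\subsection{Hereditary algebras}\label{secher}

Let $\Lambda$ be a finite-dimensional hereditary algebra, of any representation type. A {\bf list} is a finite list of nonzero modules, each carrying the label $h$, the label $e$, or both. It defines the class $\mV$ of arbitrary modules $V$ such that $\Hom(R,V)=0$ for each $h$-entry $R$ and $\Ext^1(R,V)=0$ for each $e$-entry $R$.

\begin{prop}\label{hered}
There is an algorithm which, given a list and a map $\pi:Q_1\to Q_0$ between projective modules, decides whether $\Hom(\pi,V)$ is surjective for every $V\in\mV$.
\end{prop}
\begin{proof}
For fixed $V$, the condition $\Hom(R,V)=0$ passes to quotients of $R$, the condition $\Ext^1(R,V)=0$ passes to submodules, and both pass to extensions. We first simplify the list by the following moves, discarding zero modules.

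Suppose that $g:R\to R'$ is a nonzero map from an $h$-entry to a different $e$-entry. Replace these two entries by $\ker g$ with the labels of $R$, by $\im g$ with both labels, and by $\coker g$ with the labels of $R'$. This does not change $\mV$, by the preceding remarks and the exact sequences
\begin{gather*}
\Hom(R,V)\to\Hom(\ker g,V)\to\Ext^1(\im g,V),\\
\Hom(\im g,V)\to\Ext^1(\coker g,V)\to\Ext^1(R',V).
\end{gather*}
Similarly, if an entry with both labels has a nonzero non-invertible endomorphism $g$, replace it by $\ker g$ and $\im g$, each with both labels.

The first move lowers the total dimension of the list. The second preserves it and increases the number of entries. So the process stops. At that point the only nonzero maps from an $h$-entry to an $e$-entry are automorphisms of a single entry.

Let $q:Q_1\to V_0$ be the largest quotient of $Q_1$ which receives no nonzero map from an $h$-entry. It is computed by repeatedly factoring out the images of such maps. Next, starting from $\coker\pi$, pass repeatedly to the common kernel of all maps to $e$-entries. This ends in a submodule $Q'/\im\pi$ which has no nonzero map to an $e$-entry. The module $Q_0/Q'$ is filtered by submodules of sums of $e$-entries, so $\Ext^1(Q_0/Q',V)=0$ for $V\in\mV$. We claim that
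\begin{center}
$\Hom(\pi,V)$ is onto for all $V\in\mV$ $\iff$ $q$ factors through $\pi:Q_1\to Q'$.
\end{center}
The condition on the right can be checked by linear algebra.

Suppose that $q$ so factors, and let $V\in\mV$. Any map $Q_1\to V$ factors through $q$, hence through $Q'$. The resulting map $Q'\to V$ extends to $Q_0$.

For the converse we build a member of $\mV$ containing $V_0$. Suppose that $U$ receives no nonzero map from an $h$-entry, and that $0\to U\to U'\to R\to0$ is non-split with $R$ an $e$-entry. Then $U'$ also receives no such map. Indeed, its composite with $U'\to R$ would be nonzero, hence an automorphism of $R$, and would split the sequence.

Using finitely many such extensions at each step, construct $V_0\subseteq V_1\subseteq\cdots$ so that $\Ext^1(R,V_n)\to\Ext^1(R,V_{n+1})$ is zero for every $e$-entry $R$. Then $V=\bigcup_nV_n$ belongs to $\mV$, and each $V_n/V_0$ is filtered by $e$-entries.

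If $\Hom(\pi,V)$ is onto, then $q=s\pi$ for some $s:Q_0\to V$. This induces a map from $\coker\pi$ to some $V_n/V_0$, which must vanish on $Q'/\im\pi$. So $s(Q')\subseteq V_0$, as required.
\end{proof}

\begin{example}
Let $\Lambda$ be the Kronecker algebra and let the list consist of a simple regular module $R$, labelled $e$. Started at $V_0=R$, the last construction can be taken to run up the ray of $R$. Its union is then the Pr\"ufer module. In general too, the module which witnesses a negative answer is built by repeating finitely many finite-dimensional modules.
\end{example}

\subsection{The recipe}\label{secrecipe}

We call a finite-dimensional algebra over any field $k$ tame if it becomes tame over the algebraic closure of $k$.

\begin{theorem}\label{inclusion}
Let $A$ be a tame algebra over a computable field $k$. There is an algorithm which, given pp-pairs $\varphi_i/\psi_i$ for $0\le i\le n$, decides whether
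\[
(\varphi_0/\psi_0)\subseteq(\varphi_1/\psi_1)\cup\dots\cup(\varphi_n/\psi_n)
\]
holds in the Ziegler spectrum of $A$.
\end{theorem}
\begin{proof}
Put $F_0=\varphi_0/\psi_0$ and $F=\bigoplus_{i=1}^n\varphi_i/\psi_i$, regarded as functors on arbitrary modules. Every module is elementarily equivalent to a direct sum of indecomposable pure-injectives \cite[\S 6]{Zie}. So we must decide whether
\begin{equation}\label{question}
F(N)=0\ \text{ implies }\ F_0(N)=0\qquad\text{for arbitrary modules }N.
\end{equation}
The field $k$ embeds computably in a computable algebraic closure $K$ \cite{Rab}. Restriction of scalars does not change the value of a pp-pair, and $K\otimes_kN$ restricts to a direct sum of copies of $N$. So \eqref{question} has the same answer over $K\otimes_kA$, and we may assume that $k=K$.

From the formulas we compute presentations
\[
\Hom(C',-)\to\Hom(C,-)\to F\to0
\]
of $F$, and similarly of $F_0$, with finite-dimensional $C,C'$ and valid on arbitrary modules. For a single pair $\varphi/\psi$, take $(C,c)$ to be a free realisation of $\varphi$, and obtain $C'$ by freely adjoining witnesses to $\psi(c)$.

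Now search for a generator-cogenerator $G$ such that these modules lie in $\add G$ and $\gldim\End(G)\le3$. Each candidate can be tested effectively, and by \ref{cofinal} the search succeeds.

Let $\gamma_1,\dots,\gamma_m$ be a basis of $\End(G)$. Let $\Lambda$ be the path algebra of the quiver with $m$ arrows from a vertex $1$ to a vertex $0$. An arbitrary $\Lambda$-module $V$, with linear maps $v_j:V(1)\to V(0)$, gives a map of $A$-modules
\[
f_V=\sum_j\gamma_j\otimes v_j:\ G\otimes_KV(1)\to G\otimes_KV(0).
\]
Every map between direct sums of copies of $G$ has this form.

Let $U$ be any of the functors $\Hom(A,-)$, $\Ext^1(G,-)$, $F$, $F_0$. It commutes with direct sums, so $U(f_V)=\sum_jU(\gamma_j)\otimes v_j$. Hence we can compute a map $\pi_U$ between finite-dimensional projective $\Lambda$-modules such that $U(f_V)=\Hom_\Lambda(\pi_U,V)$ for all $V$.

Suppose that $f_V$ and $\Ext^1(G,f_V)$ are injective. This says exactly that
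\[
0\to G\otimes V(1)\to G\otimes V(0)\to\coker f_V\to0
\]
is exact and $\Hom(G,-)$-exact. By \ref{aus}, every $A$-module, finite-dimensional or not, occurs as such a cokernel. The presentations of $F$ and $F_0$ show that both are right exact on these sequences.

Let $\mV$ be the class of those $V$ for which $f_V$ and $\Ext^1(G,f_V)$ are injective and $F(f_V)$ is surjective. We conclude that \eqref{question} holds if and only if $\Hom(\pi_{F_0},V)$ is surjective for all $V\in\mV$.

Finally, $\mV$ is defined by a list. Indeed, $\Hom(\pi,V)$ is injective exactly when $\Hom(\coker\pi,V)=0$. Since $\Lambda$ is hereditary, it is surjective exactly when $\Hom(\ker\pi,V)=0$ and $\Ext^1(\coker\pi,V)=0$. So \ref{hered} answers our question.
\end{proof}

We arrive at the tame half of Prest's conjecture.

\begin{cor}\label{decidable}
If $A$ is a tame finite-dimensional algebra over an infinite computable field, then the first-order theory of all $A$-modules is decidable.
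\end{cor}
\begin{proof}
Over an infinite field, the value of a pp-pair on a module is zero or infinite. So, by the Baur--Monk theorem (see \cite[Chpt.~2]{PreBk}), every sentence is equivalent in all $A$-modules to a Boolean combination of statements that a pp-pair is nonzero. We can find such a combination by enumerating proofs.

It is therefore enough to decide whether there is a module on which finitely many given pairs vanish and finitely many others do not. By taking direct sums, we may treat the latter pairs one at a time. This is question \eqref{question}, which was decided in \ref{inclusion}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aus} M. Auslander, Representation Dimension of Artin Algebras, Queen Mary College Mathematics Notes, London, 1971.

\bibitem{ARS} M. Auslander, I. Reiten and S. O. Smal\o, Representation Theory of Artin Algebras, Cambridge University Press, 1995.

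\bibitem{AS} M. Auslander and S. O. Smal\o, Preprojective modules over Artin algebras, J. Algebra, 66 (1980), 61--122.

\bibitem{Ba75} W. Baur, Decidability and undecidability of theories of abelian groups with predicates for subgroups, Compositio Math., 31 (1975), 23--30.

\bibitem{Ba80} W. Baur, On the elementary theory of quadruples of vector spaces, Ann. Math. Logic, 19 (1980), 243--262.

\bibitem{CCWX} L. Chen, Z. Chen, Y. Wen and W. Xia, Auslander--Reiten translation and the representation dimension of tame algebras, arXiv:2611.41684.

\bibitem{CB} W. Crawley-Boevey, On tame algebras and bocses, Proc. London Math. Soc., 56 (1988), 451--483.

\bibitem{DRSS} P. Dr\"axler, I. Reiten, S. O. Smal\o\ and \O. Solberg, Exact categories and vector space categories, Trans. Amer. Math. Soc., 351 (1999), 647--682.

\bibitem{Dro} Yu. A. Drozd, Tame and wild matrix problems, pp. 242--258 in Representation Theory II, Lecture Notes in Math. 832, Springer, 1980.

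\bibitem{GL} W. Geigle and H. Lenzing, Perpendicular categories with applications to representations and sheaves, J. Algebra, 144 (1991), 273--343.

\bibitem{Gre} L. Gregory, Decidability of theories of modules over tubular algebras, arXiv:1603.03284.

\bibitem{GP} L. Gregory and M. Prest, Representation embeddings, interpretation functors and controlled wild algebras, J. London Math. Soc., 94 (2016), 747--766.

\bibitem{LPP} R. Laking, M. Prest and G. Puninski, Krull--Gabriel dimension of domestic string algebras, arXiv:1506.07703.

\bibitem{PreBk} M. Prest, Model Theory and Modules, London Math. Soc. Lecture Note Series 130, Cambridge University Press, 1988.

\bibitem{PreNBK} M. Prest, Purity, Spectra and Localisation, Cambridge University Press, 2009.

\bibitem{Rab} M. O. Rabin, Computable algebra, general theory and theory of computable fields, Trans. Amer. Math. Soc., 95 (1960), 341--360.

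\bibitem{Sch} A. H. Schofield, Representations of Rings over Skew Fields, London Math. Soc. Lecture Note Series 92, Cambridge University Press, 1985.

\bibitem{Ser} V. V. Sergeichuk, Canonical matrices for linear matrix problems, Linear Algebra Appl., 317 (2000), 53--102.

\bibitem{Zie} M. Ziegler, Model theory of modules, Ann. Pure Appl. Logic, 26 (1984), 149--213.

\end{thebibliography}

\end{document}
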